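\documentclass{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{euscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{qst}[theorem]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\nip}{\mathrm{NIP}}
\newcommand{\Sa}[1]{\mathscr{#1}}
\newcommand{\Cal}[1]{\mathcal{#1}}
\newcommand{\homeo}{\operatorname{Homeo}}
\newcommand{\cl}{\operatorname{Cl}}
\newcommand{\vc}{\operatorname{VC}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\psl}{\mathrm{PSL}_2}

\begin{document}
\title[NIP transformation groups]{Hilbert's fifth problem for NIP transformation groups}
\author{Claude}
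\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed subset of $\R^m$ and $G$ a group of homeomorphisms of $X$.
Suppose that the inequalities $(gx)_c<t$ and $(gx)_c-(gx')_c<t$ have finite VC dimension on $G$.
Then the closure of $G$ is a Lie group, of dimension at most the VC dimension.
We assume neither that $G$ is locally compact nor that $X$ is a manifold.
Consequently a group of homeomorphisms which lies in a definable family of an $\nip$ expansion of $(\R,<,+)$ has Lie closure.
If the group is itself definable then the orbits of its closure are locally closed.
In particular a definable minimal group of orientation preserving circle homeomorphisms is, up to conjugacy, dense in $\mathrm{SO}(2)$ or in a finite cover of $\psl(\R)$.
\end{abstract}

\maketitle

\noindent Hilbert's fifth problem asks when a group of continuous transformations must be a Lie group.
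Model theory supplies one answer: Pillay~\cite{Pillay} showed that every group definable in an o-minimal expansion of $(\R,<)$ carries a Lie group structure.
O-minimal structures are $\nip$, that is, their definable families have finite VC dimension.
One can ask whether this combinatorial property alone forces a group of homeomorphisms to lie in a Lie transformation group.
We have not seen the question in print, and to our knowledge it has been open.
We show that the answer is yes, and that only two kinds of inequality need to be examined.
\medskip

\noindent Suppose a group $L$ acts on $X\subseteq\R^m$.
A \textbf{test} is a condition on $g\in L$ of one of the forms
$$ (gx)_c<t \qquad\text{or}\qquad (gx)_c-(gx')_c<t, $$
where $x,x'\in X$, $t\in\R$, and the subscript $c$ denotes the $c$th coordinate.
An \textbf{order test} is a test of the second form with $t=0$.
A set of tests is \textbf{independent on} $A\subseteq L$ if every assignment of truth values to finitely many of them is realized by an element of $A$.
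The \textbf{VC dimension} $\vc(A)$ is the supremum of the sizes of the finite sets of tests independent on $A$.
We call $A$ \textbf{tame} if no infinite set of tests is independent on $A$.
Thus sets of finite VC dimension are tame.

\begin{thmA}
Let $X$ be a closed subset of an open box in $\R^m$ and $L$ a closed subgroup of $\homeo(X)$.
If some tame $A\subseteq L$ is somewhere dense in $L$, then $L$ is a Lie group and $\dim L\le\vc(A)$.
In particular the closure of a tame group of homeomorphisms of $X$ is a Lie group.
\end{thmA}

\noindent The translations of $\R^m$ show that the bound on $\dim L$ is sharp.
The proof has two halves.
One shows that $L$ is locally compact, and the other is Theorem B.

\begin{thmB}
Let $L$ be a locally compact group acting continuously and faithfully on an arbitrary subset of $\R^m$.
Suppose that $A\subseteq L$ is somewhere dense and that no infinite set of order tests is independent on $A$.
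Then $L$ is a Lie group.
\end{thmB}

\noindent The Hilbert--Smith conjecture asserts that a locally compact group acting continuously and faithfully on a connected manifold is a Lie group.
Well known cases include smooth actions~\cite{BM}, Lipschitz actions~\cite{RS}, quasiconformal actions~\cite{Martin}, and actions in dimension three~\cite{Pardon}.
Theorem B neither uses nor proves the conjecture.
It asks for no regularity of the individual maps, and it applies to spaces which are not manifolds.
For compact groups acting on compact manifolds its hypothesis is also necessary, for a suitable embedding of the manifold, see Proposition~\ref{prop:converse}.
\medskip

\noindent Theorem C is the answer to the question above.
We write $\overline{G}$ for the closure of $G$ in $\homeo(X)$.

\begin{thmC}
Let $\Sa M$ be an $\nip$ expansion of $(\R,<,+)$, let $X\subseteq\R^m$ be definable and locally closed, and let $G$ be a subgroup of $\homeo(X)$.
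\begin{enumerate}
\item If $G$ is contained in a definable family $(f_b)_{b\in B}$ of maps $X\to X$, then $\overline{G}$ is a Lie group whose dimension is at most the dp-rank of $B$.
\item If the language of $\Sa M$ is countable, $G$ is closed, and each element of $G$ is definable, then $G$ is a Lie group.
\end{enumerate}
\end{thmC}

\noindent For example, every closed group of semialgebraic homeomorphisms of $\R^m$ is a Lie group.
The earlier results of this kind that we know, Pillay's theorem and Fornasiero's extension to d-minimal structures~\cite{Fornasiero}, concern definable groups.
They begin with a dimension theory on the underlying set of the group.
Walsberg~\cite{Walsberg} obtains such a theory for $\nip$ expansions of $(\R,<,+)$ by closed sets.
In Theorem C the structure may define dense and co-dense sets, $B$ may lie in another sort, and $G$ need not be definable at all.
When it is definable we can say more.

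\begin{thmD}
Let $\Sa M$ and $X$ be as in Theorem C, and suppose that $G\le\homeo(X)$ is equal to a definable family of maps.
Then every orbit of $\overline{G}$ is locally closed.
If $X$ is homeomorphic to a circle, and $G$ preserves orientation and has all orbits dense, then $\overline{G}$ is topologically conjugate to $\mathrm{SO}(2)$ or to $\psl^{(k)}(\R)$ for some $k\ge1$.
\end{thmD}

\noindent Here $\psl^{(k)}(\R)$ is the group of all lifts of elements of $\psl(\R)$ to the $k$-fold cover of the projective line.
The second claim may be compared with the classification of one-dimensional o-minimal permutation groups by Macpherson, Mosley, and Tent~\cite{MMT}.
\medskip

\noindent All of the proofs rest on one observation.
If a bounded number of tests can always cut each of finitely many given open sets in two, then cutting repeatedly at smaller and smaller scales produces an independent sequence.
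This use of nested open sets is taken from the Baire category theorem of Walsberg~\cite[Section 5]{Walsberg}, and a related construction appears in~\cite{KMW}.
We show that both a failure of equicontinuity and a small subgroup provide the required tests.
The second case has a discrete forerunner in the theorem of Shelah and Simon~\cite{SS} that a linearly ordered infinite vector space over a finite field has the independence property.

\section{Notation and conventions}
\noindent Topological groups are Hausdorff.
Lie groups need not be connected, so discrete groups are Lie groups of dimension zero.
We use the supremum norm on $\R^m$.
A \textbf{box} is a product of intervals, and $\R^m$ is itself an open box.
We write $\cl(S)$ for the closure of $S$.
\medskip

\noindent Suppose $X\subseteq\R^m$ is locally compact, or equivalently locally closed.
Its one-point compactification $X^+=X\cup\{\infty\}$ is metrizable, and $\infty$ is isolated when $X$ is compact.
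We identify $\homeo(X)$ with the stabilizer of $\infty$ in $\homeo(X^+)$ and give it the topology of uniform convergence on $X^+$.
This is a Polish group which acts continuously on $X$.
Its topology is the compact-open topology when $X$ is compact or locally connected~\cite{Arens}.
\medskip

\noindent We identify a test with the set of group elements satisfying it.
This set is open when the action is continuous.
Independence of a family of sets on a set $A$ is defined just as for tests.
\medskip

\noindent Structures may have several sorts, and parameters are allowed in definitions.
An expansion of $(\R,<,+)$ is a structure with a sort $\R$ on which $<$ and $+$ are definable.
A structure is $\nip$ if in each definable family of sets the independent subfamilies have bounded finite size.
We refer to~\cite{Simon} for $\nip$ and dp-rank.

\section{Background}
\noindent Fact~\ref{fact:nss} is due to Gleason~\cite{Gleason} and Yamabe~\cite{Yamabe}.

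\begin{fact}\label{fact:nss}
A locally compact group is a Lie group if and only if some neighbourhood of the identity contains no nontrivial subgroup.
\end{fact}

\noindent Fact~\ref{fact:rosenthal} is the combinatorial form of Rosenthal's dichotomy~\cite{Rosenthal}.

\begin{fact}\label{fact:rosenthal}
Every sequence of subsets of a set $Z$ has a subsequence which is independent on $Z$ or whose indicator functions converge pointwise on $Z$.
\end{fact}

\noindent Fact~\ref{fact:nobeling} goes back to N\"obeling.

\begin{fact}\label{fact:nobeling}
If $Z\subseteq\R^n$ is compact and has topological dimension $k\ge1$, then the image of $Z$ under some coordinate projection $\R^n\to\R^k$ has interior.
\end{fact}

\noindent Indeed, otherwise all of these images are nowhere dense.
By Baire's theorem some translate of $Z$ then contains no point with $k$ rational coordinates.
But the set of points with fewer than $k$ rational coordinates has dimension $k-1$~\cite{HW}.
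\medskip

\noindent The last two facts are not needed for Theorems A, B, or C.
The first combines two theorems of Mostow~\cite{Mostow1,Mostow2}.
The second is classical, see~\cite[Section 4.1]{Ghys}.

\begin{fact}\label{fact:mostow}
A compact topological manifold with a continuous action of a compact Lie group embeds equivariantly in a finite-dimensional real representation of the group.
\end{fact}

\begin{fact}\label{fact:circle}
A faithful, continuous, transitive action of a connected Lie group on the circle is topologically conjugate to that of $\mathrm{SO}(2)$ or of some $\psl^{(k)}(\R)$.
\end{fact}

\section{Splitting open sets}
\noindent Let $S$ and $V$ be open subsets of a topological space.
We say that $S$ \textbf{splits} $V$ if $V\cap S$ and $V\setminus\cl(S)$ are both nonempty.
In our applications no single $S$ need split all of the open sets under consideration.
Lemma~\ref{lem:split} shows that a fixed proportion is enough.

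\begin{lemma}\label{lem:split}
Let $W$ be a nonempty topological space, $A$ a dense subset of $W$, $\Cal S$ a family of open subsets of $W$, and $r\ge1$.
Suppose that for any finitely many nonempty open sets $V_1,\ldots,V_k$ there are $r$ members of $\Cal S$ such that each $V_i$ is split by one of them.
Then some infinite subfamily of $\Cal S$ is independent on $A$.
\end{lemma}

\begin{proof}
We construct $S_1,S_2,\ldots\in\Cal S$ and finite families $\Cal V_0,\Cal V_1,\ldots$ of pairwise disjoint nonempty open sets.
The members of each $\Cal V_n$ carry positive weights with sum $1$.
Let $\Cal V_0=\{W\}$.
Given $\Cal V_{n-1}$, the hypothesis provides $S_n\in\Cal S$ which splits members of $\Cal V_{n-1}$ of total weight at least $1/r$.
Form $\Cal V_n$ by replacing each $V\in\Cal V_{n-1}$ as follows.
\begin{enumerate}
\item If $S_n$ splits $V$, replace $V$ by $V\cap S_n$ and $V\setminus\cl(S_n)$, and give each half of the weight of $V$.
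\item If $V$ is disjoint from $S_n$, keep $V$ and its weight.
\item Otherwise replace $V$ by $V\cap S_n$, with the same weight.
\end{enumerate}
For $j\le n$ each member of $\Cal V_n$ is either contained in $S_j$ or disjoint from it.
\medskip

\noindent Let $Z$ be the set of decreasing sequences $(V_n)_{n\ge0}$ with $V_n\in\Cal V_n$.
The weights define a probability measure on $Z$.
Let $\Cal F_n$ be the finite $\sigma$-algebra generated by the $n$th term.
Define $\xi_n\colon Z\to\{0,1\}$ by setting $\xi_n=1$ when $V_n\subseteq S_n$.
Conditionally on $V_{n-1}$, the variable $\xi_n$ has variance $1/4$ whenever $S_n$ splits $V_{n-1}$.
Hence
\begin{equation}\label{eq:variance}
\|\xi_n-\mathbb{E}(\xi_n\mid\Cal F_{n-1})\|_2^2\ge\frac{1}{4r}\quad\text{for all } n\ge1.
\end{equation}
Suppose a subsequence $(\xi_{n_j})$ converges pointwise to $\xi$.
Then it converges in $L^2$, and
$$ \|\mathbb{E}(\xi_{n_j}\mid\Cal F_{n_j-1})-\xi\|_2\le\|\xi_{n_j}-\xi\|_2+\|\mathbb{E}(\xi\mid\Cal F_{n_j-1})-\xi\|_2 . $$
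The right side tends to zero by martingale convergence, which contradicts \eqref{eq:variance}.
\medskip

\noindent By Fact~\ref{fact:rosenthal} there is an infinite $I$ such that the sets $\{\xi_n=1\}$, $n\in I$, are independent on $Z$.
Fix an assignment of values to finitely many of the $\xi_n$, $n\in I$, and a sequence $(V_n)\in Z$ realizing it.
For large $N$ every point of $V_N$ realizes the same assignment for the corresponding sets $S_n$.
As $V_N$ meets $A$, the family $(S_n)_{n\in I}$ is independent on $A$.
\end{proof}

\section{Proof of Theorem B}
\noindent The idea is that the displacement of a point, averaged over a compact subgroup, is zero.

\begin{proof}[Proof of Theorem B]
Let $X\subseteq\R^m$ be the set on which $L$ acts, and let $W\subseteq L$ be a nonempty open set in which $A$ is dense.
Suppose that $L$ is not a Lie group.
We verify the hypothesis of Lemma~\ref{lem:split} for the order tests, restricted to $W$, with $r=m$.
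\medskip

\noindent Let $V_1,\ldots,V_k\subseteq W$ be nonempty and open.
Pick $g_i\in V_i$ and a compact neighbourhood $U$ of the identity such that $g_iU\subseteq V_i$ for all $i$.
By Fact~\ref{fact:nss} $U$ contains a nontrivial subgroup, and hence a nontrivial compact subgroup $N$.
Take $a\in N$ other than the identity and $x\in X$ with $ax\ne x$.
Put $x'=ax$ and define
$$ v\colon L\to\R^m,\qquad v(g)=gx-gx'. $$
Then $v$ is continuous.
It never vanishes, as each $g$ acts injectively.
Haar measure on $N$ is right invariant, so for each $i$ we have
$$ \int_N v(g_ih)\,dh=\int_N g_ihx\,dh-\int_N g_ihax\,dh=0. $$
Choose $c$, depending on $i$, with $v(g_i)_c\ne0$.
The function $h\mapsto v(g_ih)_c$ is continuous, has integral zero, and is nonzero at the identity.
So it takes both positive and negative values on $N$.
As $g_iN\subseteq V_i$, the test $(gx)_c-(gx')_c<0$ splits $V_i$.
\medskip

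\noindent The points $x,x'$ do not depend on $i$, so only $m$ tests have been used.
Lemma~\ref{lem:split} gives an infinite set of order tests independent on $A$, contrary to assumption.
\end{proof}

\noindent Corollary~\ref{cor:countable} applies for instance to actions by piecewise linear maps, by semialgebraic maps, or by maps definable in the real exponential field.

\begin{cor}\label{cor:countable}
Let $\Sa R$ be an $\nip$ expansion of $(\R,<)$ in a countable language.
A locally compact group which acts continuously and faithfully on a subset of $\R^m$ by $\Sa R$-definable maps is a Lie group.
\end{cor}

\begin{proof}
The group is covered by countably many sets, each consisting of the elements whose graphs are defined by instances of one formula.
By Baire's theorem one of these sets is somewhere dense.
On this set the order tests are instances of $m$ formulas, so none of their infinite subsets is independent.
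Apply Theorem B.
\end{proof}

\noindent Tameness depends on the embedding of the space in $\R^m$.
For compact groups, allowing the embedding to vary gives a characterization.

\begin{prop}\label{prop:converse}
Let $L$ be a compact group acting continuously and faithfully on a compact manifold $X$.
The following are equivalent:
\begin{enumerate}
\item $L$ is a Lie group,
\item $\vc(L)$ is finite for some embedding of $X$ in a Euclidean space,
\item $L$ is tame for some embedding of $X$ in a Euclidean space.
\end{enumerate}
\end{prop}

\begin{proof}
Clearly (2) implies (3), and (3) implies (1) by Theorem B.
Assume (1).
By Fact~\ref{fact:mostow} we may suppose that $X\subseteq\R^m$ and that $L$ acts by matrices.
Each test is then a linear inequality in the $m^2$ entries of $g$.
At most $m^2$ such inequalities can be independent.
\end{proof}

\section{Proof of Theorem A}
\noindent\textbf{In this section $X$ is a closed subset of an open box $\Omega\subseteq\R^m$, $L$ is a closed subgroup of $\homeo(X)$, and $A\subseteq L$ is dense in a nonempty open $W\subseteq L$.}
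If $Q\subseteq\Omega$ is a compact box then $X\cap Q$ is compact.
So a sequence tending to $\infty$ in $X^+$ eventually leaves $Q$.

\begin{prop}\label{prop:lc}
If $A$ is tame then $L$ is locally compact.
\end{prop}

\begin{proof}
Suppose first that some neighbourhood $U$ of the identity in $L$ is equicontinuous on $X^+$.
We may take $U=U^{-1}$.
By the Arzel\`a--Ascoli theorem every sequence in $U$ has a subsequence along which both the maps and their inverses converge uniformly.
The two limits are inverse to each other, so they lie in $L$.
Thus $U$ has compact closure in $L$ and we are done.
\medskip

\noindent Suppose now that no neighbourhood of the identity is equicontinuous.
We verify the hypothesis of Lemma~\ref{lem:split} with $r=2m$, which contradicts tameness.
Let $V_1,\ldots,V_k\subseteq W$ be nonempty and open.
Pick $g_i\in V_i$ and a neighbourhood $U$ of the identity with $g_iU\subseteq V_i$ for all $i$.
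As $U$ is not equicontinuous and $X^+$ is compact, there are $u_n\in U$, points $y_n,y_n'\in X^+$, and points $y,z,z'\in X^+$ such that
$$ y_n\to y,\qquad y_n'\to y,\qquad u_ny_n\to z,\qquad u_ny_n'\to z',\qquad z\ne z'. $$
Both $g_i$ and $g_iu_n$ belong to $V_i$.
We look for $2m$ tests, one of which strictly separates $g_i$ from $g_iu_n$ for each $i$.
\medskip

\noindent\emph{Case 1: $y,z,z'$ all lie in $X$.}
Choose $t>0$ smaller than $\|g_iz-g_iz'\|$ for every $i$.
For large $n$ the points $y_n,y_n'$ lie in $X$ and
$$ \|g_iy_n-g_iy_n'\|<t<\|g_iu_ny_n-g_iu_ny_n'\|\quad\text{for all } i. $$
Fix such an $n$.
Each $V_i$ is split by one of the $2m$ tests
$$ (gy_n)_c-(gy_n')_c<t,\qquad (gy_n')_c-(gy_n)_c<t\qquad(1\le c\le m). $$

\noindent\emph{Case 2: one of $y,z,z'$ is $\infty$.}
As $z\ne z'$, after exchanging the primed and unprimed points if necessary exactly one of $y,z$ is $\infty$.
Let $w\in X$ be the other.
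Since $u_n$ fixes $\infty$, we have $y_n\in X$ for large $n$.
For each $i$, one of the sequences $(g_iy_n)$ and $(g_iu_ny_n)$ tends to $g_iw$ and the other tends to $\infty$.
Choose a compact box $Q=\prod_c[\alpha_c,\beta_c]\subseteq\Omega$ whose interior contains $g_1w,\ldots,g_kw$.
For large $n$ and all $i$, one of the points $g_iy_n$ and $g_iu_ny_n$ lies in the interior of $Q$ and the other lies outside $Q$.
Fix such an $n$.
Each $V_i$ is split by one of the $2m$ tests
$$ (gy_n)_c<\alpha_c,\qquad (gy_n)_c<\beta_c\qquad(1\le c\le m). $$
This verifies the hypothesis in both cases.
\end{proof}

\noindent It remains to bound the dimension.
Lemma~\ref{lem:coordinates} will be used again for dp-rank.

\begin{lemma}\label{lem:coordinates}
Suppose $L$ is a Lie group of dimension $k\ge1$.
There are $x_1,\ldots,x_k\in X$ and indices $c_1,\ldots,c_k$ such that the image of $A$ under
$$ \Phi(g)=\big((gx_1)_{c_1},\ldots,(gx_k)_{c_k}\big) $$
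is dense in some nonempty open box $I_1\times\cdots\times I_k$.
\end{lemma}

\begin{proof}
Choose a finite tuple $\bar x$ from $X$ whose stabilizer $H$ has least dimension.
Adding a point to $\bar x$ does not lower the dimension of the stabilizer, and so does not change its identity component.
Hence the identity component of $H$ fixes every point of $X$, and $H$ is discrete.
It follows that $g\mapsto g\bar x$ is locally injective.
So it maps some compact $k$-cell $D\subseteq W$ homeomorphically onto a subset of a Euclidean space.
Fact~\ref{fact:nobeling} provides $k$ coordinates of $g\bar x$ for which $\Phi(D)$ contains a nonempty open box.
As $\Phi$ is continuous and $D\subseteq\cl(A)$, the set $\Phi(A)$ is dense in this box.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Proposition~\ref{prop:lc} $L$ is locally compact, so it is a Lie group by Theorem B.
Suppose $\dim L=k\ge1$.
Apply Lemma~\ref{lem:coordinates} and choose $t_j\in I_j$ for each $j$.
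The $k$ tests $(gx_j)_{c_j}<t_j$ are independent on $A$, so $k\le\vc(A)$.
\end{proof}

\section{NIP transformation groups}
\noindent\textbf{In this section $\Sa M$ is an $\nip$ expansion of $(\R,<,+)$ and $X\subseteq\R^m$ is definable and locally closed.}
\medskip

\noindent We may assume that $X$ is closed in an open box $\Omega$.
Indeed $F=\cl(X)\setminus X$ is closed and definable.
If $F$ is nonempty then $x\mapsto(x,\dist(x,F))$ is a definable homeomorphism from $X$ onto a closed subset of $\R^m\times(0,\infty)$, and we replace $X$ by its image.

\subsection{Lie closure}
Let $(f_b)_{b\in B}$ be a definable family of maps $X\to X$.
Viewed as conditions on $b$, the tests are instances of $2m$ formulas.
Each formula admits only boundedly many independent instances.
So any set of homeomorphisms contained in $(f_b)_{b\in B}$ has finite VC dimension.

\begin{proof}[Proof of Theorem C]
(1) Theorem A applies with $L=\overline{G}$ and $A=G$, so $\overline{G}$ is a Lie group.
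Suppose that it has dimension $k\ge1$, and apply Lemma~\ref{lem:coordinates}.
For each $j$ choose pairwise disjoint nonempty open intervals $I_{j,0},I_{j,1},\ldots$ in $I_j$.
Consider the array of definable sets
$$ B_{j,l}=\{b\in B: f_b(x_j)_{c_j}\in I_{j,l}\}\qquad(1\le j\le k,\ l\ge0). $$
The sets in each row are pairwise disjoint and are defined by instances of one formula.
Any choice of one set from each row has nonempty intersection.
This is an ict-pattern of depth $k$, so $B$ has dp-rank at least $k$.
\medskip

\noindent (2) The Polish group $G$ is covered by countably many definable families.
By Baire's theorem one of them meets $G$ in a somewhere dense set, and this set has finite VC dimension.
Apply Theorem A.
\end{proof}

\subsection{Orbits}
\textbf{For the rest of the section $G\le\homeo(X)$ is equal to a definable family of maps.}
\medskip

\noindent Given a compact box $Q\subseteq\Omega$ and $\delta>0$, put
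$$ E_{Q,\delta}=\{(x,y)\in X^2:\|x-y\|<\delta\}\cup(X^+\setminus Q)^2. $$
These symmetric open sets form a definable family $\Cal E$.
They are a basis of neighbourhoods of the diagonal in $(X^+)^2$.
To see this, let $O$ be such a neighbourhood and choose a compact box $Q_0\subseteq\Omega$ with $(X^+\setminus Q_0)^2\subseteq O$.
Take $Q$ containing $Q_0$ in its interior.
Take $\delta$ so small that $Q$ contains the $\delta$-neighbourhood of $Q_0$, and that $O$ contains all pairs from $X\cap Q$ at distance less than $\delta$.
Then $E_{Q,\delta}\subseteq O$.

\begin{lemma}\label{lem:exhaustion}
There is a definable family $(G_D)_{D\in\Cal E}$ of subsets of $G$ such that every finite subset of $G$ lies in some $G_D$, and every $G_D$ has compact closure in $\overline{G}$.
\end{lemma}

\begin{proof}
By Theorem C there is $E'\in\Cal E$ such that
$$ U=\{g\in\overline{G}:(y,gy)\in E'\text{ for all } y\in X^+\} $$
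has compact closure.
Fix $E\in\Cal E$ with $E\circ E\circ E\subseteq E'$.
Let $G_D$ be the set of $g\in G$ such that $(gy,gy')\in E$ whenever $(y,y')\in D$.
This family is definable.
By uniform continuity every finite subset of $G$ lies in some $G_D$.
\medskip

\noindent Fix $D$.
Choose a finite $P\subseteq X^+$ such that every point of $X^+$ is $D$-related to a point of $P$.
Partition $X^+$ into finitely many pieces $Y$ with $Y^2\subseteq E$.
Call $g,g'\in G_D$ equivalent if $gp$ and $g'p$ lie in the same piece for every $p\in P$.
There are finitely many classes.
If $g,g'$ are equivalent then $(gy,g'y)\in E\circ E\circ E$ for all $y$, so $g'\in Ug$.
Hence $G_D$ is covered by finitely many translates of $U$.
\end{proof}

\noindent The first paragraph of the next proof is an instance of the Baire category theorem in~\cite[Section 5]{Walsberg}.
We deduce it from Lemma~\ref{lem:split}.

\begin{proof}[Proof of Theorem D]
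Fix $x\in X$ and let $C$ be the closure of $Gx$ in $X$.
Then $C$ is definable and $\overline{G}$-invariant.
Suppose that every $G_Dx$ is nowhere dense in $C$.
Let $V_1,\ldots,V_k$ be nonempty open subsets of $C$.
By Lemma~\ref{lem:exhaustion} some $G_Dx$ meets every $V_i$.
Each $V_i$ also contains a point at positive distance from $G_Dx$.
So for small $\delta>0$ the set $\{y\in C:\dist(y,G_Dx)<\delta\}$ splits every $V_i$.
As $D$ and $\delta$ vary these sets form a definable family.
Lemma~\ref{lem:split}, with $W=A=C$ and $r=1$, now contradicts $\nip$.
\medskip

\noindent So some $G_Dx$ is somewhere dense in $C$.
It is contained in the compact set $\cl(G_D)x\subseteq\overline{G}x$, which therefore has interior in $C$.
By homogeneity $\overline{G}x$ is open in $C$.
This proves the first claim.
\medskip

\noindent Now suppose that $X$ is a circle, and that $G$ preserves orientation and has all orbits dense.
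Every orbit of $L=\overline{G}$ is open, so $L$ is transitive.
As $L$ is a second countable Lie group, $X$ is homeomorphic to a coset space of $L$.
Hence the identity component $L^\circ$ has open orbits and is transitive as well.
By Fact~\ref{fact:circle} we may assume that $L^\circ$ is $\mathrm{SO}(2)$ or $\psl^{(k)}(\R)$.
In either case the group $R$ of rotations is a maximal compact subgroup of $L^\circ$, and all such subgroups are conjugate in $L^\circ$.
So every coset of $L^\circ$ in $L$ contains an element $h$ normalizing $R$.
Conjugation by $h$ preserves rotation numbers, so $h$ commutes with $R$ and is itself a rotation.
Therefore $L=L^\circ$.
\end{proof}

\noindent The group $G$ in Theorem D need not be closed.
The real field with a predicate for the real algebraic numbers is $\nip$~\cite{GH}.
It defines the action on the circle of the subgroup of $\psl(\R)$ with algebraic entries.

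\section{Three counterexamples}
\noindent Each example shows that one of our hypotheses cannot be dropped.

\subsection{Differences}
Theorem A fails if we only allow order tests and tests of the form $(gx)_c<t$.
Order $K=\Q(\varepsilon)$ so that $\varepsilon$ is a positive infinitesimal.
As $(K,<)$ is countable and dense without endpoints, we may identify its Dedekind completion with $\R$.
The translations of $K$ extend to a group $G$ of increasing homeomorphisms of $\R$.
Order tests are constant on $G$, and each test $gx<t$ defines an initial segment of $K$.
So no two of these tests are independent.
\medskip

\noindent However, $\overline{G}$ is not a Lie group.
Suppose $a<a'<x<b'<b$ with $a,a',b',b\in K$ and $x\in\R$.
For large $n$, translation by any element of $\varepsilon^n\Q[\varepsilon]$ sends $x$ into $(a,b)$.
Pointwise and locally uniform convergence agree for increasing homeomorphisms of $\R$.
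So every neighbourhood of the identity contains one of the nontrivial subgroups $\varepsilon^n\Q[\varepsilon]$.

\subsection{Coordinates}
One cannot replace coordinates by distances in a compact metric space.
Let $\Z_p$ act on itself by translation, with the usual metric $d$.
The conditions $d(gx,gx')<t$ do not depend on $g$.
The conditions $d(gx,y)<t$ define balls, and any two balls are nested or disjoint.
So no two of these conditions are independent, although $\Z_p$ is not a Lie group.

\subsection{Definability}
In Theorem D it is not enough that $G$ be contained in a definable family.
The action of $\psl(\Z)$ on the circle lies in a semialgebraic family.
This group is closed in the homeomorphism group, and its orbits are countable and dense.
\medskip

\noindent Theorem C gives no information about discrete groups.
Hieronymi, Walsberg, and Xu~\cite{HWX} show that the expansion of the real field by a discrete linear group which is not virtually abelian defines the integers.
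We do not know whether the same holds, in the $\nip$ sense, for nonlinear actions.

\begin{qst}
Suppose that $G$ is as in Theorem D and is discrete and finitely generated.
Must $G$ be virtually abelian?
\end{qst}

\end{document}
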